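\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}

\newcommand{\E}[1]{\mathcal{E}^{#1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\db}{\overline{\partial}_b}
\newcommand{\vb}{\vartheta_b}
\newcommand{\boxb}{\square_b}
\newcommand{\zbar}{\overline{z}}
\newcommand{\wbar}{\overline{w}}
\newcommand{\Zbar}{\overline{Z}}
\newcommand{\HH}{\mathbb{H}^1}
\newcommand{\hM}{\hat{M}}
\newcommand{\hthe}{\hat{\theta}}
\newcommand{\hrho}{\hat{\rho}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[The Kohn Laplacian for all weights]{Solution of the tangential Kohn Laplacian for all weights on asymptotically flat CR 3-manifolds}
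\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\boxb$ on asymptotically flat pseudohermitian 3-manifolds of any positive order, with no smooth compactification assumed. When the CR Paneitz operator is non-negative, we show that $\boxb$ is invertible modulo CR functions at the decay rate $\rho^{-\mu}$ exactly when $-1<\mu<3$. At every other non-integer rate we compute its kernel and cokernel, and at every other integer rate its range is not closed. The hypothesis is necessary, and is equivalent to embeddability up to infinity. This extends a theorem of Hsiao and Yung on blow-ups of closed embeddable CR manifolds. We also prove the converse of their theorem.
\end{abstract}
\maketitle

\tableofcontents

\setlength{\parskip}{0.5em}

\section{Introduction}

Cheng, Malchiodi and Yang \cite{CMY} introduced asymptotically flat pseudohermitian 3-manifolds, whose end is modelled on the Heisenberg group, and attached a mass to them. Their positive mass theorem follows Witten's pattern. The place of the harmonic spinor is taken by $\db\beta$, where $\boxb\beta=0$ and $\beta$ is asymptotic to the coordinate $\zbar$; see \cite{Cheng} for a survey.

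The function $\beta$ was constructed by Hsiao and Yung, first by a weighted $L^2$ theory \cite{HY15} and then by an $L^p$ theory \cite{HY18}. Both constructions apply to the blow-up at a point of a smooth closed embeddable CR manifold. The main theorem of \cite{HY18} solves a particular equation $\boxb u=f$ with $u=O(\rho^{-\mu})$, where $1<\mu<2$ and $\rho$ is the Heisenberg norm. The solution operator of \cite{HY15} covers $0<\mu<2$. We know of no later extension of these results.

Three questions remain: which rates $\mu$ are possible, which asymptotically flat manifolds are allowed, and whether embeddability is needed. We answer all three. The full interval of invertibility is $-1<\mu<3$, and outside it we determine what happens for every real $\mu$. The result holds on an asymptotically flat manifold of any positive order if and only if the CR Paneitz operator is non-negative. Finally, on every closed non-embeddable manifold, the equation of Hsiao and Yung is itself unsolvable for some blow-up satisfying their other hypotheses.

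For elliptic operators, theories of this kind are due to McOwen \cite{McO}, Lockhart and McOwen \cite{LM} and Bartnik \cite{Bar}; for subelliptic operators see Chiu \cite{Chiu}. There one treats the operator as a small perturbation of its flat model. This is not possible for $\boxb$ in dimension 3, since arbitrarily small changes of the CR structure can destroy the closed range property \cite{Burns,BE}. We obtain closed range by applying the Bochner formula of Chanillo, Chiu and Yang \cite{CCY} to a contact form with a cylindrical end. This yields a CR function $w$ of quadratic growth. Conjugation by such a function is the central device of \cite{HY15,HY18}. Using all real powers of $w$, we turn the problem into one about a family of Toeplitz operators, and these can be compared with their flat models.

Section~\ref{sect:def} fixes notation, Section~\ref{sect:P} collects the earlier results that we use, and Section~\ref{sect:result} states our theorems. Section~\ref{sect:spaces} introduces weighted spaces, in which we solve $\db$ in Section~\ref{sect:dbar}. The key splitting of $(0,1)$ forms is proved for the Heisenberg group in Section~\ref{sect:model} and in general in Section~\ref{sect:reduction}. The main theorem follows in Section~\ref{sect:box}. The converse statements occupy Sections~\ref{sect:equiv} and~\ref{sect:converse}.

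\section{Basic notation and asymptotically flat manifolds} \label{sect:def}

We use the conventions of \cite[Section 2]{HY18}. All CR manifolds are smooth, connected, strongly pseudoconvex, 3-dimensional and without boundary. A contact form $\theta$ determines the volume form $\theta\wedge d\theta$ and inner products $(\cdot,\cdot)$ on functions and on $(0,1)$ forms. We write $\vb$ for the formal adjoint of $\db$, and $\boxb=\vb\db$. The horizontal Tanaka--Webster derivative is $\nabla_b$, and the scalar curvature is $R_\theta$.

On the Heisenberg group $\HH=\mathbb{C}\times\mathbb{R}$ put
$$
\theta_0=dt-i(\zbar\,dz-z\,d\zbar),\qquad \Zbar_0=\tfrac{1}{\sqrt2}(\partial_{\zbar}-iz\partial_t),\qquad w_0=|z|^2-it,\qquad \rho=|w_0|^{1/2}.
$$
The functions $z$ and $w_0$ are CR, and $\re w_0\ge0$. The dilations are $\delta_r(z,t)=(rz,r^2t)$.

Let $M$ be the union of a compact set and an end identified with $\{\rho\ge r_0\}\subset\HH$. We extend $\rho$ from a neighborhood of infinity to a smooth function $\rho\ge1$ on $M$. For $\mu\in\mathbb{R}$, let $\E{\mu}$ be the Fr\'echet space of $f\in C^\infty(M)$ such that $r^\mu f\circ\delta_r$ stays bounded in $C^\infty_{\rm loc}(\HH\setminus\{0\})$ as $r\to\infty$. Put $\E{\infty}=\bigcap_\mu\E{\mu}$. Fix a smooth $\eta\colon\mathbb{R}\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and set $\eta_r=\eta(\rho/r)$ and $\chi_r=1-\eta_r$. A function defined near infinity, such as $z$, is regarded as a function on $M$ after multiplication by a fixed $\eta_r$.

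We call $(M,\theta)$ \emph{asymptotically flat of order $\tau>0$} if on the end $T^{0,1}M$ has a unit frame
$$
\Zbar=\Zbar_0+a\Zbar_0+bZ_0+c\,\partial_t,\qquad a,b\in\E{\tau},\quad c\in\E{\tau-1}.
$$
We may and shall assume that $c=0$. Indeed, apply Moser's proof of Gray's stability theorem to the segment from $\rho^{-2}\theta_0$ to $\rho^{-2}\theta$. It produces vector fields that are $O(\rho^{-\tau})$, with all derivatives, in a dilation invariant Riemannian metric. Their flow matches the contact planes near infinity, preserves each $\E{\mu}$, and changes $z$ and $w_0$ by elements of $\E{\tau-1}$ and $\E{\tau-2}$. None of our statements is affected.

On the end we identify a $(0,1)$ form $\alpha$ with the function $\alpha(\Zbar)$, and we use the same symbols for spaces of functions and of forms. Both $\db$ and $\vb$ then map $\E{\mu}$ to $\E{\mu+1}$.

The manifolds of \cite[Definition 2.1]{CMY} are asymptotically flat of order 2. So are the blow-ups considered in \cite{HY15,HY18}, namely
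\begin{equation} \label{eq:blowup}
M=\hM\setminus\{p\},\qquad \theta=G^2\hthe,\qquad 0<G\in\frac{1}{2\pi\hrho^2}+A+\E{1}.
\end{equation}
Here $\hM$ is closed, $A$ is a constant, and $\hthe$ and $\hrho$ are the contact form and the Heisenberg norm of CR normal coordinates at $p$. The coordinates on the end are obtained from these by an inversion and a constant dilation \cite[Section 2]{CMY}. Thus $\rho\simeq\hrho^{-1}$, and our spaces $\E{\mu}$ of functions are those of \cite{HY18}. If $G\in(2\pi\hrho^2)^{-1}+\E{2}$, the blow-up has order 4.

\section{The CR Paneitz operator and embeddability} \label{sect:P}

The CR Paneitz operator $P_\theta$ is a real, formally self-adjoint operator of order four in horizontal derivatives, and it annihilates constants. For $u\in C_c^\infty(M)$ the number $(P_\theta u,u)$ does not depend on $\theta$; see \cite{CMY,Tak25}. We write $P_\theta\ge0$ if it is non-negative for all such $u$. The integrated Bochner formula of Chanillo, Chiu and Yang \cite[Proposition 2.1]{CCY}, with $P_\theta$ normalized as in \cite{CMY,HY18}, reads
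\begin{equation} \label{eq:Bochner}
\|\nabla_b\gamma\|^2+(R_\theta\gamma,\gamma)+\tfrac14(P_\theta u,u)=3\|\vb\gamma\|^2,\qquad \gamma=\db u,\quad u\in C_c^\infty(M).
\end{equation}
Here $|\nabla_b\gamma|^2=|u_{,\bar1\bar1}|^2+|u_{,\bar11}|^2$. We also use the next three theorems.

\begin{thm}[Boutet de Monvel \cite{BdM}, Burns \cite{Burns}, Kohn \cite{Koh86}] \label{thm:closed}
A closed CR manifold is embeddable in some $\mathbb{C}^K$ if and only if $\db$ has closed range in $L^2$.
\end{thm}

\begin{thm}[Takeuchi \cite{Tak20}] \label{thm:Tak}
On a closed embeddable CR manifold, $P_\theta\ge0$.
\end{thm}

\begin{thm}[Kohn \cite{Koh85}; see also Christ \cite{Christ}] \label{thm:Kohn}
Let $U'\Subset U$ be relatively compact open sets in a CR manifold. Let $(L,L^*)$ be $(\db,\db^*)$ or $(\db^*,\db)$, the formal adjoint being taken for any smooth inner products. If $v$ and $g=Lv$ lie in $L^2(U)$, and $L^*g\in H^s(U)$ with $s\ge0$, then
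$$
\|g\|_{H^{s+1/2}(U')}+\|\nabla_bg\|_{L^2(U')}\le C\big(\|L^*g\|_{H^s(U)}+\|g\|_{L^2(U)}+\|v\|_{L^2(U)}\big).
$$
\end{thm}

Here $H^s$ is the ordinary Sobolev space, and no embeddability is assumed. In one characteristic cone $L^*$ is subelliptic and one estimates $g$. In the other $L^*L$ is subelliptic and one estimates $v$. The bound for $\nabla_bg$ follows from the $H^{1/2}$ bound by integration by parts, because in a local frame $[L,L^*]$ has order one. The proof uses only a lower bound for the Levi form and finitely many derivatives of the coefficients. Hence $C$ is uniform over $C^\infty$-compact families of structures and inner products.

For a Hilbert space realization of $\db$, let $V_\lambda$ be the union, over $0<\lambda'<\lambda$, of the spectral subspaces of $\db\db^*$ for $[\lambda',\lambda]$. If some $V_\lambda$ is finite dimensional, then $\db$ has closed range. The operators $\db$ and $\db^*$ are bijections between the spectral subspaces of $\db^*\db$ and $\db\db^*$ for $[\lambda',\lambda]$. So on a closed manifold $\hM$, Theorem~\ref{thm:Kohn} and induction on $s$ give
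\begin{equation} \label{eq:Vsmooth}
V_\lambda\subset\db C^\infty(\hM).
\end{equation}

The following observation is the compact prototype of our closed range argument. It removes the positive curvature assumption from the embedding theorem of \cite{CCY}, and so answers the last problem in \cite[Section 4]{Tak25}.

\begin{prop} \label{prop:compact}
A closed CR manifold with $P_\theta\ge0$ is embeddable.
\end{prop}

\begin{proof}
By (\ref{eq:Bochner}) and (\ref{eq:Vsmooth}), $\|\nabla_b\gamma\|^2\le(3+\sup|R_\theta|)\|\gamma\|^2$ for $\gamma\in V_1$. Since $\|\gamma\|_{H^{1/2}}\lesssim\|\nabla_b\gamma\|+\|\gamma\|$, Rellich's lemma shows that $V_1$ is finite dimensional. Now apply Theorem~\ref{thm:closed}.
\end{proof}

\section{Statement of the main results} \label{sect:result}

Let $(M,\theta)$ be asymptotically flat of order $\tau>0$. Put
$$
\cH^\mu=\{h\in\E{\mu}:\db h=0\},\qquad \cF^{\mu}=\{f\in\E{\mu}:(f,h)=0\text{ for all }h\in\cH^\infty\}.
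$$
If $u$ lies in any $\E{\mu}$, then $\boxb u$ is orthogonal to $\cH^\infty$, by integration by parts. So we have a continuous map of Fr\'echet spaces
\begin{equation} \label{eq:map}
\boxb\colon\E{\mu}/\cH^\mu\longrightarrow\cF^{\mu+2}.
\end{equation}
For $x\in\mathbb{R}$, let $d(x)$ be the number of pairs of integers $a,b\ge0$ with $a+2b<x$.

\begin{thm} \label{thm:main}
Suppose that $P_\theta\ge0$.
\begin{enumerate}[(i)]
\item If $-1<\mu<3$, then (\ref{eq:map}) is bijective.
\item If $\mu<-1$ is not an integer, then (\ref{eq:map}) is surjective, and its kernel has dimension $d(-1-\mu)$.
\item If $\mu>3$ is not an integer, then (\ref{eq:map}) is injective, and its range has codimension $d(\mu-3)$. The range consists of those $f$ that are orthogonal to all $v\in\bigcup_{\mu'>2-\mu}\E{\mu'}$ with $\boxb v=0$.
\item If $\mu$ is an integer other than $0,1,2$, then the range of (\ref{eq:map}) is not closed.
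\end{enumerate}
\end{thm}

\begin{cor} \label{cor:beta}
Suppose that $P_\theta\ge0$.
\begin{enumerate}[(a)]
\item Let $-2<\delta<2$. If $\tilde\beta$ lies in some $\E{k}$ and $\boxb\tilde\beta\in\E{3+\delta}$, then $\boxb u=\boxb\tilde\beta$ for some $u\in\E{1+\delta}$.
\item Let $0<\sigma\le\tau$ and $\sigma<4$. There is $\beta\in\zbar+\E{\sigma-1}$ with $\boxb\beta=0$, and it is unique modulo CR functions.
\end{enumerate}
\end{cor}

Both parts are immediate from (i), since $\boxb\zbar\in\E{1+\tau}$. By Theorem~\ref{thm:Tak}, every blow-up (\ref{eq:blowup}) of an embeddable $\hM$ has $P_\theta\ge0$. The main theorem of \cite{HY18} is (a) for these blow-ups, with $\tilde\beta\in\zbar+\E{1}$ (up to normalization) and $0<\delta<1$. The function $\tilde\beta$ of \cite{CMY} has $\boxb\tilde\beta\in\E{4}$, so we now get $u\in\E{2}$, with no loss. By Theorem~\ref{thm:main}, statement (a) is false for $\delta=-2$ and for all $\delta\ge2$.

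The hypothesis of Theorem~\ref{thm:main} cannot be weakened:

\begin{thm} \label{thm:equiv}
For an asymptotically flat $(M,\theta)$ the following are equivalent.
\begin{enumerate}[(a)]
\item $M$ is embeddable up to infinity: there is a CR embedding $F\colon M\to\mathbb{C}^K$ with $F_1\in z+\E{\eps-1}$ and $F_2\in w_0+\E{\eps-2}$, for some $K$ and some $\eps>0$.
\item Every relatively compact open subset of $M$ is CR equivalent to an open subset of a closed embeddable CR manifold.
\item $P_\theta\ge0$.
\item The map (\ref{eq:map}) is bijective for $\mu=0$.
\end{enumerate}
For a blow-up (\ref{eq:blowup}), these hold if and only if $\hM$ is embeddable.
\end{thm}

We do not know whether the conditions on $F_1$ and $F_2$ can be omitted from (a). Our last theorem shows that embeddability is needed even for the single equation treated in \cite{HY15,HY18}.

\begin{thm} \label{thm:converse}
Let $\hM$ be closed and not embeddable. Then there are $p\in\hM$ and a positive $G\in(2\pi\hrho^2)^{-1}+\E{2}$ such that, on the blow-up, $f=\boxb\zbar$ lies in $\E{5}$, but $\boxb u=f$ has no solution in $\bigcup_{\mu>1}\E{\mu}$.
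\end{thm}

Thus the conclusion of the main theorem of \cite{HY18} holds for all $p$ and $G$ exactly when $\hM$ is embeddable.

\section{A scale of weighted spaces} \label{sect:spaces}

Fix a large integer $j_0$. For $j>j_0$ let $[f]_{s,j}$ be the $H^s$ norm of $f\circ\delta_{2^j}$ on $\{1<\rho<4\}\subset\HH$. Let $[f]_{s,j_0}$ be the $H^s$ norm of $f$ on $\{\rho<2^{j_0+2}\}\subset M$. Define
$$
H^s_\nu=\Big\{f:\sum_j\big(2^{j(\nu+2)}[f]_{s,j}\big)^2<\infty\Big\},\qquad B^\mu=\Big\{f:\sup_j2^{j\mu}[f]_{0,j}<\infty\Big\},
$$
and $H^\infty_\nu=\bigcap_sH^s_\nu$. Then $L^2_\nu:=H^0_\nu$ is a Hilbert space with the equivalent norm $\|\rho^\nu f\|$, and it is dual to $L^2_{-\nu}$ under $(\cdot,\cdot)$. Also $f\in\E{\mu}$ if and only if $\sup_j2^{j\mu}[f]_{s,j}<\infty$ for every $s$. For $\nu'<\nu$ we have
$$
H^\infty_\nu\subset\E{\nu+2}\subset H^\infty_{\nu'},\qquad L^2_\nu\subset B^{\nu+2}\subset L^2_{\nu'}.
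$$

Let $D_\nu\colon L^2_{\nu-1}\to L^2_\nu$ be $\db$ with its maximal domain. The cut-offs $\chi_r$ and Friedrichs' lemma show that $C_c^\infty$ is a core. Hence $D_\nu^*$ is $\rho^{2-2\nu}\vb\rho^{2\nu}$ with its maximal domain. Put
$$
\cR_\nu=\operatorname{Ran}D_\nu,\qquad \cN_\nu=\{\alpha\in L^2_\nu:\vb\alpha=0\},\qquad \cK_\nu=\cR_\nu\cap\cN_\nu .
$$
The annihilator of $\cR_\nu$ is $\cN_{-\nu}$.

\begin{lem} \label{lem:reg}
For the realization $D_\nu$ we have $V_\lambda\subset\db H^\infty_{\nu-1}$. If $\cR_\nu$ is closed, then the solution $J\gamma$ of least norm of $D_\nu u=\gamma\in\cR_\nu$ satisfies, for $s\ge0$,
$$
\|J\gamma\|_{H^{s+1/2}_{\nu-1}}+\|\nabla_bJ\gamma\|_{L^2_\nu}\lesssim\|\gamma\|_{H^s_\nu}.
$$
Likewise, the solution of least norm of $D_\nu^*\alpha=f\in\operatorname{Ran}D_\nu^*$ then satisfies $\|\alpha\|_{H^s_\nu}\lesssim\|f\|_{H^s_{\nu-1}}$.
\end{lem}

\begin{proof}
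The pull-backs of $(T^{0,1}M,4^{-j}\theta)$ by $\delta_{2^j}$ converge in $C^\infty_{\rm loc}(\HH\setminus\{0\})$. So Theorem~\ref{thm:Kohn} holds uniformly on the rescaled annuli, and summing over $j$ gives its global version in the weighted spaces. The first assertion now follows as (\ref{eq:Vsmooth}) did. If $D_\nu$ has closed range, then $J\gamma=D_\nu^*v$ with $\|v\|\lesssim\|J\gamma\|\lesssim\|\gamma\|$ in the respective Hilbert spaces. We apply the global estimate with $L=D_\nu^*$. The last assertion is symmetric.
\end{proof}

\section{Solution of $\db$} \label{sect:dbar}

We first treat one weight, and then reach the others by conjugation.

\begin{prop} \label{prop:cr}
If $P_\theta\ge0$, then $\cR_{-1}$ is closed.
\end{prop}

\begin{proof}
In this proof all norms and derivatives refer to the contact form $\theta_c=\rho^{-2}\theta$. Its $L^2$ spaces of functions and of forms are $L^2_{-2}$ and $L^2_{-1}$, so its adjoint of $\db$ is $D_{-1}^*$.

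On $\HH$, the non-negative sublaplacian of $\varphi(\rho)$ is a positive multiple of $-|z|^2\rho^{-2}(\varphi''+3\varphi'/\rho)$. Take $\varphi=\rho^{-1}$. The transformation law of scalar curvature shows that the curvature $W$ of $\rho^{-2}\theta_0$ is a positive multiple of $|z|^2/\rho^2$. Therefore $R_{\theta_c}=W+o(1)$ at infinity.

The function $W$ is non-negative, and it is bounded below by a positive constant on some ball in $\{1<\rho<2\}$. The Poincar\'e inequality \cite{Jer}, used along chains of balls, gives
$$
\int_{1<\rho<2}|f|^2\lesssim\int_{1/2<\rho<4}\big(|\nabla_bf|^2+W|f|^2\big)\quad\text{on }\HH .
$$
Let $\gamma\in\db C_c^\infty(M)$. Apply this to $f=|\gamma|\circ\delta_{2^j}$, use $|\nabla_b|\gamma||\le|\nabla_b\gamma|$, sum over large $j$, and absorb the $o(1)$ term. For a fixed compact set $M_0$ we get
$$
\|\gamma\|^2\le C\big(\|\nabla_b\gamma\|^2+(R_{\theta_c}\gamma,\gamma)\big)+C'\|\gamma\|_{L^2(M_0)}^2 .
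$$
Now $P_{\theta_c}\ge0$ and $R_{\theta_c}$ is bounded. Hence (\ref{eq:Bochner}) yields
$$
\|\gamma\|^2+\|\nabla_b\gamma\|^2\lesssim\|D_{-1}^*\gamma\|^2+\|\gamma\|^2_{L^2(M_0)}.
$$
By density this holds on $\db H^\infty_{-2}$, and so on $V_\lambda$ by Lemma~\ref{lem:reg}. There $\|D^*_{-1}\gamma\|^2\le\lambda\|\gamma\|^2$. For small $\lambda$ we conclude that $\|\gamma\|+\|\nabla_b\gamma\|\lesssim\|\gamma\|_{L^2(M_0)}$ on $V_\lambda$. By Rellich's lemma, $V_\lambda$ is finite dimensional.
\end{proof}

\begin{lem} \label{lem:w}
Suppose that $\cR_{-1}$ is closed, or that $\db\E{0}$ is closed in $\E{1}$. Then for some $\eps>0$ there are CR functions $\zeta\in z+\E{\eps-1}$ and $w\in w_0+\E{\eps-2}$ on $M$, with $w\ne0$ and $|\arg w|\le3\pi/4$ everywhere.
\end{lem}

\begin{proof}
Choose an even integer $N>0$ with $\eps:=2/N<\tau$. Consider $h_1=w_0^{1/N}$ and $h_2=zw_0^{1/N-1/2}$. The functions $h_ie^{-\sqrt{w_0}/n}$ belong to $\E{\infty}$, are bounded in $\E{-\eps}$, and tend to $h_i$ in $C^\infty_{\rm loc}$ as $n\to\infty$. They are annihilated by $\Zbar_0$ outside a fixed compact set. So their images under $\db$ are bounded in $\E{1+\tau-\eps}$, and converge to $\db h_i$ in $\E{1+\sigma}$ for $0<\sigma<\tau-\eps$.

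Under either hypothesis it follows that $\db h_i=\db v_i$ with $v_i\in\E{0}$. In the first case we use Lemma~\ref{lem:reg} and the inclusions $\E{1+\sigma}\subset H^\infty_{-1}$ and $H^\infty_{-2}\subset\E{0}$. Put $g_i=h_i-v_i$. Then $\zeta=g_2g_1^{N/2-1}$ and $w=g_1^N+C$ have the required properties when $C>0$ is large.
\end{proof}

From here to the end of Section~\ref{sect:box} we assume that $P_\theta\ge0$, and we fix such a $w$. For real $s$, multiplication by $w^s$ commutes with $\db$, and multiplication by $\wbar^s$ commutes with $\vb$. Both are isomorphisms that lower all weights by $2s$. Hence every $\cR_\nu$ is closed, and
\begin{equation} \label{eq:conj}
\cR_\nu=w^{-\nu/2}\cR_0,\qquad\cN_\nu=\wbar^{-\nu/2}\cN_0 .
\end{equation}

The CR functions $e_n=e^{-\sqrt w/n}$ lie in $\E{\infty}$, are bounded by $1$, and tend to $1$. Multiplying by $\overline{e_n}$, we see that $\bigcap_\nu\cN_\nu$ is dense in each $\cN_{-\nu}$. So $\cR_\nu$ is the annihilator of this fixed space in $L^2_\nu$. In particular
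\begin{equation} \label{eq:consistent}
\cR_{\nu'}\cap L^2_\nu\subset\cR_\nu\quad\text{for all }\nu,\nu'.
\end{equation}
Similarly $\cH^\infty$ is dense in $\ker D_0$. Indeed, if $u_k\in C_c^\infty$ tends to $h\in\ker D_0$ in graph norm, then the functions $e_n(u_k-J\db u_k)\in\cH^\infty$ approximate $h$. Since $D_0^*=\rho^2\vb$ has closed range, we obtain
\begin{equation} \label{eq:rangevb}
\operatorname{Ran}(\vb\colon L^2_0\to L^2_1)=\{f\in L^2_1:(f,h)=0\text{ for all }h\in\cH^\infty\}.
\end{equation}

\begin{prop} \label{prop:dbar}
Let $\mu\in\mathbb{R}$.
\begin{enumerate}[(a)]
\item If $\gamma\in B^{\mu+1}$ lies in some $\cR_{\nu}$ and $\vb\gamma\in\E{\mu+2}$, then $\gamma\in\db\E{\mu}$.
\item $\vb\E{\mu+1}=\cF^{\mu+2}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use a partition of unity made of Gaussian CR functions, in the spirit of Baouendi and Treves \cite{BT}. For $y\in\mathbb{R}$ let
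$$
g_y=(2/\pi)^{1/4}\exp\big(-(\tfrac12\log w-y)^2\big),\qquad\text{so that}\quad\int_{\mathbb{R}}g_y^2\,dy=1 .
$$
On the $j$-th rescaled annulus, each derivative of $g_y$ is $O(e^{-|j\log2-y|})$.

We claim that any $\gamma\in B^{\mu+1}\cap\cR_\nu$ is $\db u$ for some $u\in B^\mu$, and that $u\in\E{\mu}$ if $\gamma\in\E{\mu+1}$. Multiplying by a power of $w$, we may take $\mu=1$. By (\ref{eq:consistent}), the forms $g_y\gamma$ lie in $\cR_0$. They are bounded in $H^s_0$ uniformly in $y$, where $s=0$ in the first case and $s$ is arbitrary in the second. Lemma~\ref{lem:reg} gives $2^j[J(g_y\gamma)]_{s,j}\lesssim1$. So
$$
u=\int_{\mathbb{R}}g_y\,J(g_y\gamma)\,dy
$$
satisfies $2^j[u]_{s,j}\lesssim\int e^{-|j\log2-y|}dy\lesssim1$ and $\db u=\gamma$. This proves the claim.

For (a), the claim gives $\gamma=\db u$ with $u\in B^\mu$. Theorem~\ref{thm:Kohn} on the rescaled annuli, with $L^*=\vb$, then shows that $\gamma\in\E{\mu+1}$. Now use the claim again.

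In (b), one inclusion is integration by parts. For the other we reduce to $\mu=1$ by a power of $\wbar$. If $f\in\cF^3$, then $\overline{g_y}f$ is orthogonal to $\cH^\infty$ and bounded in each $H^s_1$. By (\ref{eq:rangevb}) and Lemma~\ref{lem:reg}, the least solutions $\alpha_y$ of $\vb\alpha_y=\overline{g_y}f$ exist and are bounded in each $H^s_0$. Then $\alpha=\int\overline{g_y}\,\alpha_y\,dy$ lies in $\E{2}$, and $\vb\alpha=f$.
\end{proof}

So $\db$ and $\vb$ have no exceptional weights. Those of $\boxb$ come from the relative position of $\cR_\nu$ and $\cN_\nu$. Call $\nu$ \emph{regular} if $|\nu|\notin\{2,3,4,\dots\}$.

\begin{prop} \label{prop:split}
If $\nu$ is regular, then $\dim\cK_\nu=d(-\nu-2)$, and $\cR_\nu+\cN_\nu$ is the annihilator of $\cK_{-\nu}$ in $L^2_\nu$.
\end{prop}

The proof takes up the next two sections. Note for now that $L^2_0$ is the orthogonal sum of $\cR_0$ and $\cN_0$. In particular $\cK_\nu=0$ for $\nu\ge0$. Let $Q$ and $\Pi=I-Q$ be the orthogonal projections onto $\cR_0$ and $\cN_0$.

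\section{A model case: the Heisenberg group} \label{sect:model}

In this section $M=\HH$. It is CR equivalent to an open subset of the sphere, so $P_{\theta_0}\ge0$ and Section~\ref{sect:dbar} applies. We write $Q_0$ and $\Pi_0$ for the two projections. Since $\vb=-Z_0$, the operator $\Pi_0$ is the conjugate of the Szeg\H{o} projection. Off the diagonal, its kernel is a constant multiple of
\begin{equation} \label{eq:kernel}
\big(\overline{w_0(x)}+w_0(y)-2\,\overline{z(x)}\,z(y)\big)^{-2};
\end{equation}
see \cite[Chapter XII]{Stein}. We subtract Taylor polynomials from this kernel, as McOwen \cite{McO} did for the Laplacian.

\begin{lem} \label{lem:model}
On $\HH$, if $\nu>0$ is regular, then $\cR_\nu+\cN_\nu$ has codimension $d(\nu-2)$ in $L^2_\nu$.
\end{lem}

\begin{proof}
The moments $\alpha\mapsto\int\alpha\,z^aw_0^b$ with $a+2b<\nu-2$ are $d(\nu-2)$ independent continuous functionals on $L^2_\nu$. We show that $\cR_\nu+\cN_\nu$ is their common kernel.

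They vanish on $\cR_\nu$, because $\overline{z^aw_0^b}\in\cN_{-\nu}$. If $\alpha\in\cN_\nu$, then $\overline\alpha$ is a square integrable CR function. So the Euclidean Fourier transform of $\alpha$ is supported in a closed half-space, on which the variable dual to $t$ has a fixed sign. The same holds for the integrable function $z^aw_0^b\alpha$. Its Fourier transform is continuous, and hence vanishes at the origin. So the moments vanish on $\cN_\nu$.

Conversely, let $\alpha\in L^2_\nu$ have vanishing moments. It suffices to show that $\Pi_0\alpha\in L^2_\nu$, for then $Q_0\alpha\in\cR_\nu$ by (\ref{eq:consistent}). Let $n$ be the least non-negative integer greater than $\nu-2$. As $\nu$ is regular, the vanishing moments are those with $a+2b<n$. Put $A_0=\{\rho<2\}$, $A_k=\{2^k\le\rho<2^{k+1}\}$ for $k\ge1$, and $c_k=2^{k\nu}\|\alpha\|_{L^2(A_k)}$.

Fix $j\ge3$. Write $\alpha=\alpha'+\alpha''$, where $\alpha'$ is the restriction of $\alpha$ to the $A_k$ with $k\le j-3$. For $\alpha''$ we use $\|\Pi_0\alpha''\|\le\|\alpha''\|$. If $x\in A_j$ and $y\in A_k$ with $k\le j-3$, then $|w_0(y)|+2|z(x)z(y)|\le\frac9{16}|w_0(x)|$. Therefore (\ref{eq:kernel}) equals
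$$
\sum_{a+2b<n}p_{ab}(x)\,z(y)^aw_0(y)^b+O(2^{kn-j(n+4)}),\qquad p_{ab}(x)=O(2^{-j(a+2b+4)}).
$$
The moments of $\alpha'$ are the negatives of those of $\alpha''$. Since $A_k$ has volume $O(2^{4k})$, the Cauchy--Schwarz inequality gives
$$
2^{j\nu}\|\Pi_0\alpha\|_{L^2(A_j)}\lesssim\sum_{k\le j-3}2^{(k-j)(n+2-\nu)}c_k+\sum_{k\ge j-2}\Big(2^{(j-k)\nu}+\sum_{0\le m<n}2^{(j-k)(\nu-m-2)}\Big)c_k .
$$
The numbers $n+2-\nu$, $\nu$ and $\nu-m-2$ are positive. By Young's inequality, the left side is square summable in $j$.
\end{proof}

\section{Reduction to the model case} \label{sect:reduction}

We return to a general $M$. Let $1_r$ be the indicator function of $\{\rho>r\}$. For large $r$, we regard both $1_rQ1_r$ and $1_rQ_01_r$ as operators on $L^2(\{\rho>r\})$ with the flat measure.

\begin{lem} \label{lem:compare}
\begin{enumerate}[(a)]
\item If $g$ is continuous and tends to $0$ at infinity, then $[Q,g]$ is compact on $L^2_0$.
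\item $\|1_rQ1_r-1_rQ_01_r\|\to0$ as $r\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By uniform approximation we may take $g\in C_c^\infty$. With $u=JQ\alpha$ we have $gQ\alpha=\db(gu)-u\,\db g$. So $\Pi gQ\alpha=-\Pi(u\,\db g)$, and $\Pi gQ$ is compact by Lemma~\ref{lem:reg} and Rellich's lemma. Hence so is $[Q,g]=(\Pi\overline gQ)^*-\Pi gQ$.

(b) Let $\alpha,\alpha'$ be unit vectors supported in $\{\rho>r\}$. Choose a real cut-off $\phi$ with $\phi=0$ for $\rho\le\sqrt r$, $\phi=1$ for $\rho\ge r$, and $|\nabla_b\phi|\lesssim(\rho\log r)^{-1}$. In the flat inner product,
\begin{equation} \label{eq:diff}
(Q\alpha,\alpha')-(Q_0\alpha,\alpha')=(\phi Q\alpha,\Pi_0\alpha')-(\Pi\alpha,\phi Q_0\alpha').
\end{equation}
By Lemma~\ref{lem:reg}, $Q\alpha=\db u$ with $\|u/\rho\|+\|\nabla_bu\|\lesssim1$. Thus
$$
\phi Q\alpha=\Zbar_0(\phi u)-u\,\Zbar_0\phi+\phi\,(\Zbar-\Zbar_0)u .
$$
The first term on the right is orthogonal to $\Pi_0\alpha'$, and the others have norm $O(1/\log r)$. This bounds the first term on the right of (\ref{eq:diff}). The second is bounded in the same way, with $M$ and $\HH$ interchanged. Changing the volume form there costs only $O(r^{-\tau/2})$.
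\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
For a bounded function $a$, let $T(a)=Qa|_{\cR_0}$. Put $a_\nu=(\wbar/w)^{\nu/2}=e^{-i\nu\arg w}$. By (\ref{eq:conj}), multiplication by $\wbar^{\nu/2}$ maps $L^2_\nu$, $\cN_\nu$ and $\cR_\nu$ onto $L^2_0$, $\cN_0$ and $a_\nu\cR_0$. Hence
\begin{equation} \label{eq:Toep}
\cK_\nu\cong\ker T(a_\nu),\qquad L^2_\nu/(\cR_\nu+\cN_\nu)\cong\operatorname{coker}T(a_\nu).
\end{equation}
Let $\nu>0$ be regular. We claim that $T(a_\nu)$ is Fredholm of index $-d(\nu-2)$. On $\HH$ this is true by Lemma~\ref{lem:model}.

Put $b_r=\exp(-i\nu\,\eta_r\arg w_0)-1$, which vanishes for $\rho\le r$. Then $a_\nu=(1+b_r)e^{ig}$, where $g$ is real, continuous, and tends to $0$ at infinity. By Lemma~\ref{lem:compare}(a), $T(e^{-isg})$ inverts $T(e^{isg})$ modulo compact operators for every real $s$. By continuity in $s$, the index of $T(e^{ig})$ is $0$. Moreover $T(a_\nu)-T(1+b_r)T(e^{ig})$ is compact. Consequently, if one of the operators
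$$
T(a_\nu),\qquad T(1+b_r),\qquad I+Qb_rQ,\qquad T_r:=I+b_r1_rQ1_r
$$
is Fredholm, then all four are, and their indices agree. Here the third is the direct sum of the second and the identity of $\cN_0$. The last two are $I+XY$ and $I+YX$, with $X=Q1_r$ and $Y=b_r1_rQ$.

Applying this on $\HH$, we find that $T^0_r=I+b_r1_rQ_01_r$ is Fredholm of index $-d(\nu-2)$. Since $Q_0$ commutes with dilations, the operators $T_r^0$ are all unitarily equivalent. So there is $c>0$, independent of $r$, such that any operator within distance $c$ of $T^0_r$ is Fredholm of the same index. By Lemma~\ref{lem:compare}(b), $T_r$ is such an operator when $r$ is large. This proves the claim.

Since $\cK_\nu=0$, the operator $T(a_\nu)$ is injective, and its cokernel has dimension $d(\nu-2)$. Its adjoint $T(a_{-\nu})$ is therefore surjective, with kernel of that dimension. By (\ref{eq:Toep}), for regular $\nu$ of either sign, $\dim\cK_\nu=d(-\nu-2)$ and $\cR_\nu+\cN_\nu$ is closed. The annihilator of this sum is $\cN_{-\nu}\cap\cR_{-\nu}=\cK_{-\nu}$.
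\end{proof}

\section{Solution of $\boxb$} \label{sect:box}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)--(iii)]
In these cases $\nu=\mu-1$ is regular. Choose $\eps>0$ so that all $\nu'\in[\nu-\eps,\nu+\eps]$ are regular. On this interval the spaces $\cK_{\nu'}$ are nested and have constant dimension, so they coincide. The same is true of the $\cK_{-\nu'}$.

If $u\in\E{\mu}$ and $\boxb u=0$, then $\db u\in\cK_{\nu-\eps}=\cK_\nu$. Conversely $\cK_\nu\subset\db\E{\mu}$ by Proposition~\ref{prop:dbar}(a). So $\db$ identifies the kernel of (\ref{eq:map}) with $\cK_\nu$, which has dimension $d(-1-\mu)$.

We turn to the range. Choose finite dimensional spaces $X$ and $X'$ of smooth compactly supported forms, in duality with $\cK_\nu$ and $\cK_{-\nu}$ respectively. By Proposition~\ref{prop:split},
$$
L^2_{\nu'}=(\cR_{\nu'}\cap X^\perp)\oplus\cN_{\nu'}\oplus X',\qquad \nu'=\nu\pm\eps .
$$
The summands are closed and decrease with $\nu'$. So the two projections onto the first summand are bounded and agree on $L^2_{\nu+\eps}$. Call them $\Gamma$.

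Let $f\in\cF^{\mu+2}$. By Proposition~\ref{prop:dbar}(b), $f=\vb\alpha$ with $\alpha\in\E{\mu+1}$. Write $\alpha=\sum_k\alpha_k$, with $\alpha_k$ supported where $\rho\simeq2^k$; the sum converges in $L^2_{\nu-\eps}$. The two bounds for $\Gamma$ give
$$
2^{j(\mu+1)}[\Gamma\alpha_k]_{0,j}\lesssim2^{-\eps|j-k|},
$$
so $\Gamma\alpha\in B^{\mu+1}$. If $\alpha$ is orthogonal to $\cK_{-\nu}$, it has no component in $X'$, and so $\vb\Gamma\alpha=f$. Proposition~\ref{prop:dbar}(a) then gives $u\in\E{\mu}$ with $\db u=\Gamma\alpha$, and thus $\boxb u=f$.

Our description of the kernel, at the rate $2-\mu+\eps$, shows that $\cK_{-\nu}$ consists of the forms $\db v$ with $v\in\E{2-\mu+\eps}$ and $\boxb v=0$. For such $v$, integration by parts gives $(\alpha,\db v)=(f,v)$. So the orthogonality just used amounts to $\dim\cK_{-\nu}=d(\mu-3)$ conditions on $f$. They are independent, as one sees by taking $\alpha\in X'$. They are also necessary, since $(\boxb u,v)=(u,\boxb v)$ whenever $u\in\E{\mu}$ and $v\in\E{\mu'}$ with $\mu+\mu'>2$.
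\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
Let $m\ge1$ be an integer, and $\sigma=\min(\tau,\frac12)$. Since $Z_0\Zbar_0\zbar^m=0$, we have $\boxb\zbar^m\in\cF^{\sigma-m+2}$. By (i) and (ii) there is $v\in\zbar^m+\E{\sigma-m}$ with $\boxb v=0$. For large $j$,
\begin{equation} \label{eq:size}
[\db v]_{0,j}\simeq2^{j(m-1)}.
\end{equation}

First let $\mu=m+2$, and put $\ell_r(f)=(f,\chi_rv)$. If $f=\boxb u$ with $u\in\E{\mu}$, then $\ell_r(f)=(u,\boxb(\chi_rv))$ stays bounded as $r\to\infty$. It also stays bounded if $f$ has compact support. By (iii) at the rate $\mu+\frac12$, there is a finite dimensional $X\subset C_c^\infty$ with $\vb C_c^\infty\subset\boxb\E{\mu}+X$. If $\boxb\E{\mu}$ were closed, this sum would be closed. Then $\ell_r(f)$ would stay bounded for each $f$ in the closure of $\vb C_c^\infty$ in $\E{\mu+2}$. But let
$$
\alpha=\frac{\db v}{\rho^{2m+2}\log(1+\rho)} .
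$$
Then $\chi_r\alpha\to\alpha$ in $\E{\mu+1}$, so $\vb\alpha$ is in that closure. On the other hand $\ell_r(\vb\alpha)=(\alpha,\chi_r\db v)+O(1)$, which by (\ref{eq:size}) grows like $\log\log r$. This is a contradiction.

Now let $\mu=-m$. For $0<a<1$ put $\varphi(\rho)=\log^a(1+\rho)$. Define $\varphi_r$ by $\varphi_r'=\chi_r\varphi'$ and $\varphi_r(1)=\varphi(1)$. Then $\varphi_rv\in\E{\mu}$. Since $\boxb v=0$ and $\varphi_r'\to\varphi'$ in $\E{1}$, we have $\boxb(\varphi_rv)\to\boxb(\varphi v)$ in $\E{\mu+2}$. If the range were closed, there would be $u_a\in\varphi v+\E{\mu}$ with $\boxb u_a=0$. By (\ref{eq:size}), $[\db u_a]_{0,j}\simeq j^a2^{j(m-1)}$ for large $j$. So the functions $u_a\in\E{\mu-1/2}$, $0<a<1$, would be linearly independent modulo CR functions. This contradicts (ii).
\end{proof}

\section{Embeddability up to infinity} \label{sect:equiv}

We now prove Theorem~\ref{thm:equiv}. The implication (b)$\Rightarrow$(c) follows from Theorem~\ref{thm:Tak} and the invariance of $(P_\theta u,u)$, and (c)$\Rightarrow$(d) is part of Theorem~\ref{thm:main}.

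\begin{proof}[Proof that (d) implies (a)]
By the open mapping theorem, $\boxb^{-1}\vb$ is a continuous left inverse of $\db\colon\E{0}/\cH^0\to\E{1}$. So $\db\E{0}$ is closed, and Lemma~\ref{lem:w} provides $\zeta$ and $w$. On the rescaled annuli, $(\zeta,w)$ converges in $C^1$ to the embedding $(z,w_0)$, and $|w|/\rho^2\to1$. Hence there is a compact set $M_0$ outside which $(\zeta,w)$ is an immersion, and which contains every pair of distinct points with the same image. It remains to embed $M_0$ by CR functions on $M$.

We use the argument of Boutet de Monvel \cite{BdM}. Near any $q\in M$ there are smooth functions $\phi_1,\phi_2,\psi$ that vanish at $q$ and are CR to infinite order there, such that $(\phi_1,\phi_2)$ is an immersion and $\re\psi(x)\ge c|x-q|^2$. Let $\chi$ be a cut-off near $q$. The images under $\db$ of $\chi e^{-\lambda\psi}$ and $\chi\phi_ie^{-\lambda\psi}$ tend to $0$ in $C_c^\infty$ as $\lambda\to\infty$. By the continuity above, these three functions differ from elements of $\cH^0$ by $o(1)$ in $\E{0}$. So $\cH^0$ separates $q$ from any other point, and gives an immersion at $q$. By compactness, finitely many elements of $\cH^0$ embed $M_0$.
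\end{proof}

\begin{proof}[Proof that (a) implies (b)]
The Cayley transform
$$
\mathcal C(\zeta,w)=\Big(\frac{2\zeta}{w+1},\frac{w-1}{w+1}\Big)
$$
maps $\{\re w=|\zeta|^2\}$ onto the unit sphere minus $(0,1)$. For large $r$, the CR map $\xi=\mathcal C(F_1/r,F_2/r^2)$ is defined on all of $M$. As $r\to\infty$, it becomes uniformly close to $\mathcal C(z/r,w_0/r^2)$ on the end, and to $(0,-1)$ on the rest of $M$. After rescaling, the approximation is in $C^\infty$ on compact annuli. So for large $r$, the map $\xi$ embeds the band $\Sigma=\{|\re\xi_2|<\frac12\}\subset M$ onto $\partial\Omega\cap\{|\re\xi_2|<\frac12\}$, where $\Omega$ is a smooth strongly convex domain close to the ball. The set $M_-=\{\re\xi_2<-\frac14\}\subset M$ is relatively compact, and contains any given compact set once $r$ is large.

A smooth CR function $f$ on $\Sigma$ extends holomorphically to $\Omega\cap\{|\re\xi_2|<\frac12\}$, smoothly up to $\Sigma$. This is Lewy's argument \cite{Lewy}. The integrals of $f\xi_1^k\,d\xi_1$, $k\ge0$, over the curves $\partial\Omega\cap\{\xi_2=c\}$ are holomorphic in $c$. They tend to $0$ along the boundary arcs where the curves shrink to points, so they vanish. The Cauchy integral in $\xi_1$ then gives the extension.

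Intersect $\Omega$ with a very large ball and round off the corner. We obtain a smooth strongly convex $\Omega'\subset\Omega\cap\{\re\xi_2<\frac14\}$ that agrees with $\Omega$ where $\re\xi_2\le-\frac18$. Glue $M_-$ to the cap $\partial\Omega'\cap\{\re\xi_2>-\frac12\}$ along $\{-\frac12<\re\xi_2<-\frac14\}$. The result is a closed CR manifold $M'$ containing $M_-$, and $F|_{M_-}$ extends to a CR map on $M'$. The extension embeds the cap, since its first two components determine $\xi$. It embeds $M_-$ by hypothesis. Finally, $\re\xi_2$ separates the cap from the rest of $M'$. So $M'$ is embeddable.
\end{proof}

It remains to consider a blow-up. If $\hM$ is embeddable, then (b) is clear. Conversely, assume (c) and let $u\in C^\infty(\hM)$. In computing $(P_{\hthe}u,u)$ we may assume $u(p)=0$. Then $\chi_ru$ and its first two horizontal derivatives on $\hM$ are $O(r)$, and they are supported in a set of volume $O(r^{-4})$. Hence $(P_{\hthe}u,u)=\lim_{r\to\infty}(P_{\hthe}(\eta_ru),\eta_ru)\ge0$. By Proposition~\ref{prop:compact}, $\hM$ is embeddable. This finishes the proof of Theorem~\ref{thm:equiv}.

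\section{Non-solvability on non-embeddable manifolds} \label{sect:converse}

In this section we prove Theorem~\ref{thm:converse}. All operators now act on the closed manifold $\hM$, and $\|\cdot\|_s$ is the $H^s(\hM)$ norm. We write $\equiv$ for equality modulo smoothing operators.

\begin{thm}[Duistermaat--Sj\"ostrand \cite{DS}] \label{thm:DS}
Let $L=\db+\omega$, where $\omega$ is a smooth $(0,1)$ form, and fix smooth inner products. There are pseudolocal operators $Y$ and $S$, bounded on every $H^s$, such that
$$
LY+S\equiv I,\qquad SL\equiv0,\qquad S^*\equiv S .
$$
\end{thm}

The result in \cite{DS} concerns scalar operators whose principal symbol $\ell$ satisfies $\{\ell,\overline\ell\}\ne0$ at its zeros. Here that condition is strong pseudoconvexity. The three relations determine $S$ modulo smoothing operators, so the operators obtained in local trivializations patch together. Let $Y_0$ and $S_0$ be those for $L=\db$ and one fixed contact form.

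Call $p\in\hM$ \emph{good} if $\boxb u=\boxb\zbar$ has a solution in $\bigcup_{\mu>1}\E{\mu}$ for every blow-up at $p$ with $G\in(2\pi\hrho^2)^{-1}+\E{2}$. These blow-ups have order 4, so $\boxb\zbar\in\E{5}$.

\begin{prop} \label{prop:good}
If $p$ is good, there is $\chi\in C^\infty(\hM)$, equal to $1$ near $p$, with the following property. For every sufficiently large $m$, the estimate
$$
\|\chi S_0\alpha\|_{-m}\lesssim\|\alpha\|_{-m-1}
$$
holds on a subspace of finite codimension in $\db C^\infty(\hM)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:converse}, assuming Proposition~\ref{prop:good}]
Suppose that all points are good. By compactness there is $m$ such that $\|S_0\alpha\|_{-m}\lesssim\|\alpha\|_{-m-1}$ on a subspace of finite codimension in $\db C^\infty(\hM)$. Taking adjoints in Theorem~\ref{thm:DS}, we have
\begin{equation} \label{eq:adj}
\alpha=S_0\alpha+Y_0^*\db^*\alpha+E\alpha,
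\end{equation}
where $E$ and $\db^*S_0$ are smoothing. For $\alpha\in V_\lambda$ we have $\|\db\db^*\alpha\|_0\le\sqrt\lambda\,\|\db^*\alpha\|_0$. Pairing (\ref{eq:adj}) with $\db\db^*\alpha$ therefore gives
$$
\|\db^*\alpha\|_0^2\le C\sqrt\lambda\,\|\db^*\alpha\|_0^2+C\|\db^*\alpha\|_0\|\alpha\|_{-m-1}.
$$
For small $\lambda$ we get $\|\db^*\alpha\|_0\lesssim\|\alpha\|_{-m-1}$. By (\ref{eq:Vsmooth}) and (\ref{eq:adj}), it follows that $\|\alpha\|_{-m}\lesssim\|\alpha\|_{-m-1}$ on a subspace of finite codimension in $V_\lambda$. By Rellich's lemma, $V_\lambda$ is finite dimensional. So $\hM$ is embeddable, by Theorem~\ref{thm:closed}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
The idea is to differentiate the solution with respect to $G$. Baire's theorem supplies the uniformity needed for this.

\emph{Step 1: a smooth problem on $\hM$.} In CR normal coordinates at $p$ there is a smooth function $\psi$, equal to $2\pi(|z|^2-it)+O(\hrho^6)$, such that $\db\psi$ vanishes to infinite order at $p$. It is obtained from formal power series and Borel's lemma, with no use of embeddability; see \cite[Sections 8 and 10]{HY18}. Since $|\arg\psi|<3\pi/4$ near $p$, we can extend $\psi$ to $\hM$ with no zero other than $p$. Then $L=\db+\psi^{-1}\db\psi$ has smooth coefficients, and $\db(\psi v)=\psi Lv$.

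Let $\cB$ be the set of positive $b\in C^\infty(\hM)$ such that $b-1$ vanishes to infinite order at $p$. It is a Baire space. For $b\in\cB$, the function $G=b^{1/2}|\psi|^{-1}$ lies in $(2\pi\hrho^2)^{-1}+\E{2}$. From now on $z$ is again the coordinate on the end of $M=\hM\setminus\{p\}$. Put $\gamma_*=\psi^{-1}\db\zbar$ and $v=u/\psi$. The equation $\boxb u=\boxb\zbar$ becomes
\begin{equation} \label{eq:b}
L^*\big(b(\gamma_*-Lv)\big)=0\quad\text{on }M,
\end{equation}
where $L^*$ is the adjoint for $\hthe$. If $u\in\E{\mu}$ with $\mu>1$, then $v$ and $Lv$ are in $L^2(\hM)$. Note that a first order horizontal equation with $L^2$ data and $L^2$ solution extends across $p$. This is because $\|\nabla_b\chi_r\|_{L^2(\hM)}\to0$.

\emph{Step 2: variation of $b$.} Let $\cB_n$ be the set of $b$ for which (\ref{eq:b}) has a distributional solution with $\|v\|_0+\|Lv\|_0\le n$. These sets are closed by weak compactness, and they cover $\cB$ because $p$ is good. So some $\cB_n$ contains a neighborhood of some $b_0$.

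Let $u_0\in\E{\mu}$, $\mu>1$, be a solution for $b_0$, and put $\gamma=\gamma_*-L(u_0/\psi)$. There is a compact neighborhood $U$ of $p$ such that $|\gamma|_{\hthe}\simeq\hrho^{-4}$ on $U\setminus\{p\}$. All derivatives of $\gamma$ grow at most like powers of $\hrho^{-1}$. Weight the inner product on forms by $b_0$, so that the adjoint of $L$ becomes $L^\dagger=L^*b_0$. For this inner product, take $Y$ and $S$ from Theorem~\ref{thm:DS}. Let $Q$ now denote the orthogonal projection onto $\overline{\operatorname{Ran}L}$, and $\Pi=I-Q$ the one onto $\ker L^\dagger$.

There are $k\ge4$ and $0<\eps_0<\frac12$ such that $b_0(1+\eps\varphi)\in\cB_n$ whenever $0<\eps\le\eps_0$ and $\varphi$ is real, vanishes to infinite order at $p$, and has $\|\varphi\|_{C^k}\le1$. Subtract the equations (\ref{eq:b}) for $b_0(1+\eps\varphi)$ and for $b_0$. We obtain $y_\eps$ with $\|y_\eps\|_0+\|Ly_\eps\|_0\lesssim1$ and
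$$
L^\dagger\big(\eps\varphi\gamma-(1+\eps\varphi)Ly_\eps\big)=0 .
$$
Since $\|\varphi\gamma\|_0\lesssim1$, this holds across $p$. Hence $Ly_\eps=\eps Q(\varphi\gamma)-\eps Q(\varphi Ly_\eps)$. It follows first that $\|Ly_\eps\|_0\lesssim\eps$, and then that $\|Q(\varphi\gamma)-\eps^{-1}Ly_\eps\|_0\lesssim\eps$.

Put $x_\eps=\eps^{-1}SLy_\eps$. As $SL$ is smoothing, for every $N$ we have
$$
\|SQ(\varphi\gamma)-x_\eps\|_0\lesssim\eps,\qquad\|x_\eps\|_{3N}\lesssim_N\eps^{-1}.
$$
By interpolation, $\|x_\eps-x_{\eps/2}\|_N\lesssim_N\eps^{1/3}$. Summing over $\eps=2^{-j}\eps_0$ gives $\|SQ(\varphi\gamma)\|_N\lesssim_N1$.

Now let $\phi$ be a smooth form with compact support in $U\setminus\{p\}$. Then $\phi=\varphi\gamma$ for a complex valued $\varphi$. By Taylor's theorem at $p$, $\|\varphi\|_{C^k}\lesssim\|\phi\|_{C^{l}}$ for some fixed $l$. Treating the real and imaginary parts of $\varphi$ separately, we get
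\begin{equation} \label{eq:SQ}
\|SQ\phi\|_N\lesssim_N\|\phi\|_{C^l}\quad\text{for all }N.
\end{equation}
By density, this holds for all smooth $\phi$ supported in $U$ whose $l$-jet at $p$ vanishes.

\emph{Step 3: duality.} From $Y^*L^\dagger+S^*\equiv I$ we get $\Pi\phi=S^*\Pi\phi+E\Pi\phi$ with $E$ smoothing. So $\Pi\phi-S^*\phi=-S^*Q\phi+E\Pi\phi$. For $\phi$ as above, (\ref{eq:SQ}) gives $\|\Pi\phi-S^*\phi\|_N\lesssim_N\|\phi\|_{C^l}$. In particular $\Pi\phi$ is a smooth element of $\ker L^\dagger$.

Let $\alpha=\db h$ with $h\in C^\infty(\hM)$, and put $\sigma=\alpha/\psi$. Since $h/\psi=O(\hrho^{-2})$, we have $\sigma=L(h/\psi)$ as distributions on $\hM$. Hence $(\sigma,\Pi\phi)=0$, and
$$
|(S\sigma,\phi)|=|(\sigma,S^*\phi-\Pi\phi)|\lesssim_N\|\sigma\|_{-N}\|\phi\|_{C^l}.
$$
Fix finitely many smooth forms supported in $U$ whose $l$-jets at $p$ form a basis, and require $S\sigma$ to annihilate them. These are finitely many linear conditions on $\alpha$. Under them, the last bound holds for all smooth $\phi$ supported in $U$. So $\|\tilde\chi S\sigma\|_{-m}\lesssim_N\|\sigma\|_{-N}$ for $m\ge l+2$, where $\tilde\chi$ is supported in $U$ and equals $1$ near $p$.

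Next, $\alpha=\psi\sigma$ equals $\db(\psi Y\sigma)+\psi S\sigma$ plus a smoothing operator applied to $\sigma$. Choose $\chi$ equal to $1$ near $p$ and supported in the interior of $\{\tilde\chi=1\}$. Both $S_0\db$ and $\chi S_0(1-\tilde\chi)$ are smoothing. Therefore
$$
\|\chi S_0\alpha\|_{-m}\lesssim_N\|\alpha/\psi\|_{-N}\quad\text{for all }N.
$$
Finally, $|\psi|$ is bounded below by a multiple of the squared Riemannian distance to $p$. So if $N$ is large in terms of $m$, then $\|\phi/\overline\psi\|_{m+1}\lesssim\|\phi\|_N$ for all smooth $\phi$ whose $(N-2)$-jet at $p$ vanishes. After finitely many further linear conditions on $\alpha$, duality gives $\|\alpha/\psi\|_{-N}\lesssim\|\alpha\|_{-m-1}$. This proves the proposition.
\end{proof}

\noindent\textbf{Remark.} This proof does not identify $p$ or $G$. On a Rossi sphere every choice fails, including the Green's function. There $T^{0,1}$ is spanned by a divergence free vector field $W$. All continuous CR functions are even, and there are non-constant real analytic ones \cite{Burns}. Write $\theta=G^2\theta_{\rm std}$, and suppose that $\beta\in\zbar+\E{\eps-1}$, $\eps>0$, solves $\boxb\beta=0$. Then $h=\overline{G^2W\beta}$ is CR off $p$, and $|h|\simeq\hrho^{-6}$ near $p$. Take a non-constant real analytic CR function $\phi$ with $\phi(p)=0$. Then $\phi^7h$ is continuous and CR on the whole sphere, so it is even. Thus $h$ is even and hence bounded near $p$, a contradiction.

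\end{document}
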